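\documentclass[10pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{Theorem}{Theorem}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}

\newcommand{\zs}{{\mathbb Z}}
\newcommand{\qs}{{\mathbb Q}}
\newcommand{\cs}{{\mathbb C}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\eps}{\varepsilon}
\newcommand{\si}{\sigma}

\begin{document}

\title[Self-avoiding walks by length and endpoint]
{Self-avoiding walks counted by length and endpoint are not D-finite}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Enumeration -- Self-avoiding walks -- D-finite series}
\subjclass[2020]{05A15, 82B41}

\begin{abstract}
We count all self-avoiding walks on the square lattice, with the same weight on every step, by their length and the position of their endpoint. We prove that this generating function is not D-finite. The same holds for the series in one variable in which a walk ending at abscissa $m$ has weight $y^m$, for every non-zero rational $y$ with at most ten exceptions. The value $y=1$ is among the exceptions and remains open. The proof splits the series into layers, indexed by a number of parallel strands, and determines the first term of infinitely many of them.
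\end{abstract}

\maketitle

\section{Introduction}

A \emph{self-avoiding walk} (SAW) on the square lattice is a nearest-neighbour path that starts at the origin and has no repeated vertex. The number $c_n$ of $n$-step SAW is expected to grow like $\mu^n n^{11/32}$, and their size like $n^{3/4}$; see~\cite{MS}. On the honeycomb lattice, the constant $\mu$ is known~\cite{DCS}, and the exponent $3/4$ is established in the recent preprint~\cite{OAI}. The square lattice is far less well understood: the bound $c_n\le \mu^n\exp(o(n^{1/3}))$ has only just been obtained~\cite{Lu}.

For a combinatorialist, the first question is whether these walks can be counted exactly. A standard way to make it precise is to ask if their generating function is \emph{D-finite}, that is, if it satisfies a linear differential equation with polynomial coefficients in each of its variables. The answer has long been believed to be negative, and two lines of work support this belief.

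The first one studies subclasses. Partially directed walks have a rational generating function. But some families of prudent walks~\cite{prudent} have a series that is not D-finite, and so do the weakly directed bridges of Bacher and Bousquet-M\'elou~\cite{weakly}, whose growth constant is about $2.54$. Of course, this proves nothing about the class of all SAW.

The second one changes the model, by giving independent weights to horizontal and vertical steps. Guttmann and Enting~\cite{GE} proposed to test solvability by examining the poles of the coefficients of such \emph{anisotropic} series. Conway and Guttmann~\cite{CG} found in this way strong evidence against D-finiteness for SAW, and Rechnitzer~\cite{R1,R2} proved that the anisotropic series of self-avoiding polygons is not D-finite. These arguments are lost when the two weights are made equal.

In this paper we keep all walks, and give the same weight to all steps. As is customary in the classification of lattice walks~\cite{BMM}, we record the position of the endpoint. Its abscissa $x(\omega)$ will be enough. Let
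\[
G(t,y)=\sum_{\omega} t^{|\omega|}y^{x(\omega)}
=1+(y+2+y^{-1})t+(y^2+4y+2+4y^{-1}+y^{-2})t^2+\cdots,
\]
where $|\omega|$ is the length of the SAW $\omega$. In physical terms, $G$ is the Fourier transform of the two-point function along an axis. For $y>0$ it describes a polymer pulled by a force $\log y$.

\begin{Theorem}\label{thm:two}
The series $G(t,y)$ satisfies no non-trivial linear differential equation with polynomial coefficients, either in $t$ or in $y$. In particular, the generating function of square lattice self-avoiding walks, counted by length and endpoint, is not D-finite.
\end{Theorem}

A series in two variables may well have D-finite specializations without being D-finite. We rule this out for almost all values of $y$.

\begin{Theorem}\label{thm:one}
Let $y$ be either a transcendental complex number, or a non-zero rational number distinct from $\pm1$, $\pm2$, $\pm4$, $\pm\frac12$, $\pm\frac14$. Then $G(t,y)\in\cs[[t]]$ is not D-finite.
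\end{Theorem}

To our knowledge, these are the first results of this kind for the unrestricted, isotropic planar model. We stress that they do not cover $G(t,1)=\sum_n c_nt^n$.

The proof rests on an expansion of the form $[y^m]G=\sum_{c\ge1}t^{cm}P_c(m;t)$, in which the $c$-th term, or \emph{layer}, describes $c$ strands running from one end of the walk to the other. The first layer is the formal counterpart of the Ornstein--Zernike term~\cite{CC}. The whole sum is an analogue of the multi-particle expansion of Ising correlations~\cite{WMTB}, which underlies Nickel's conjecture of a natural boundary~\cite{Nickel}. A D-finite series can only have finitely many layers. The difficulty is that $P_c$ is a signed sum, with massive cancellations. We show that, for $k\ge7$ odd,
\[
P_k(m;t)=8\,t^{5k-9}+O(t^{5k-8}).
\]

The idea of sorting walks by their vertical steps, and of relating poles to sets of horizontal steps that can be stretched together, comes from~\cite{CG,R1,R2}. Garrabrant and Pak~\cite{GP} have used congruences to disprove D-finiteness, and specializations of Ising series have recently been studied in~\cite{LT,Tu}. None of these results is needed below.

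The layers are defined in Section~\ref{sec:def}. Their first terms are expressed through \emph{half-walks} in Section~\ref{sec:half}, and computed in Section~\ref{sec:order}. Both theorems are derived in Section~\ref{sec:nature}. Section~\ref{sec:final} discusses what is left open.

\section{Skeletons and layers: definition}\label{sec:def}

Horizontal lattice lines are called \emph{rows}, and the space between two consecutive rows is a \emph{gap}. A vertical step is called a \emph{bond}. A walk with $n$ bonds is made of $n+1$ horizontal \emph{segments}, some of which may be reduced to a point. Its \emph{nodes} are its origin, its bonds and its endpoint, numbered $0,1,\ldots,n+1$ along the walk. Each segment joins two consecutive nodes, which are \emph{partners} in the row of this segment. A node \emph{touches} the rows of its segments. Thus a bond touches two rows, and has one partner in each.

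The \emph{skeleton} $h$ of the walk is the word formed by its bonds, each of them North or South. We write $|h|=n$. The skeleton determines the row of every segment, and the walk is then determined by the abscissas $u_0=0,u_1,\ldots,u_{n+1}$ of its nodes. It is self-avoiding if and only if the segments of each row are pairwise disjoint.

This condition only depends on the relative order of the $u_i$. We encode this order by an ordered partition $\pi=(C_1,\ldots,C_r)$ of the nodes into classes of equal abscissa, listed from left to right. We say that $\pi$ is \emph{admissible} if the condition holds. The \emph{cuts} of $\pi$ are the sets $C_1\cup\cdots\cup C_i$, for $1\le i<r$.

A segment \emph{leaves} a set $D$ of nodes if exactly one of its two nodes is in $D$. The \emph{width} $w(D)$ is the number of such segments. If $D$ is a cut of an admissible partition, then $w(D)\ge1$, and each row contains at most one segment leaving $D$. Finally, let $\eps(D)=\mathbf 1_{0\in D}-\mathbf 1_{n+1\in D}$, and denote
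\[
\si(z)=\frac{z}{1-z}.
\]
Summing over the distances between consecutive classes gives
\begin{equation}\label{eq:chain}
G(t,y)=\sum_h t^{|h|}F_h(t,y),\qquad
F_h(t,y)=\sum_{\pi}\ \prod_{D}\si\bigl(t^{w(D)}y^{\eps(D)}\bigr),
\end{equation}
where $\pi$ runs over admissible partitions and $D$ over the cuts of $\pi$. For instance, the empty skeleton gives $1+\si(ty)+\si(t/y)$.

Let $G_m(t)$ denote the coefficient of $y^m$ in $G(t,y)$.

\begin{Proposition}\label{prop:layers}
For $m\ge1$, we have
\begin{equation}\label{eq:layers}
G_m(t)=\sum_{c\ge1}t^{cm}P_c(m;t),\qquad P_c(m;t)=\sum_{j\ge0}p_{c,j}(m)\,t^j,
\end{equation}
where each $p_{c,j}$ is a polynomial that takes integer values on $\zs$. These values are even if $c\ge2$.
\end{Proposition}

\begin{proof}
Let $n=|h|$. By~\eqref{eq:chain}, $F_h$ is a polynomial of degree at most $n+1$ in the quantities $\si(t^cy^{\pm1})$, $1\le c\le n+1$. Its coefficients are rational functions of $t$ that belong to $\zs[[t]]$. We apply repeatedly the identities
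\[
\si(z)\si(qz)=\frac{q\si(z)-\si(qz)}{1-q},\qquad
\si(z)\si(q/z)=\si(q)\bigl(1+\si(z)+\si(q/z)\bigr),
\]
with $q$ a positive power of $t$. This yields the partial fraction expansion
\begin{equation}\label{eq:pf}
F_h=r^h_0(t)+\sum_{1\le c,e\le n+1}
\Bigl(r^h_{c,e}(t)\,\si(t^cy)^e+\bar r^{\,h}_{c,e}(t)\,\si(t^c/y)^e\Bigr),
\end{equation}
whose coefficients are still in $\zs[[t]]$. The series $r_{c,e}=\sum_h t^{|h|}r^h_{c,e}$ is a multiple of $t^{\max(c,e)-1}$. Hence~\eqref{eq:layers} holds with
\begin{equation}\label{eq:Pc}
P_c(m;t)=\sum_{e\ge1}\binom{m-1}{e-1}r_{c,e}(t).
\end{equation}
The empty skeleton only contributes to $c=1$. The other skeletons come in pairs with the same $F_h$, by exchanging North and South.
\end{proof}

The next two sections are devoted to the following result.

\begin{Proposition}\label{prop:key}
Let $k\ge7$ be odd. Then $p_{k,j}=0$ for $j<5k-9$, and $p_{k,5k-9}=8$.
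\end{Proposition}

\section{From layers to half-walks}\label{sec:half}

In this section and the next one, $k\ge7$ is a fixed odd integer. The \emph{order} of a power series in $t$, denoted $\ord$, is its $t$-adic valuation.

\subsection{Poles and residues}

Set $y=v/t^k$ in~\eqref{eq:pf}, and expand in $t$. We obtain a power series. All its terms have coefficients that are Laurent polynomials in $v$, except for the terms $r^h_{k,e}(t)\si(v)^e$. In view of~\eqref{eq:Pc}, Proposition~\ref{prop:key} will follow if we prove that
\begin{equation}\label{eq:goal}
\sum_h t^{|h|}F_h(t,v/t^k)=8\,\si(v)\,t^{5k-9}+\sum_{j\le 5k-9}R_j(v)\,t^j+O(t^{5k-8}),
\end{equation}
for some Laurent polynomials $R_j$.

Different cuts may give the same pole at $v=1$. To separate them, we attach a variable $v_i$ to each node, subject to $\prod_i v_i=1$, and define
\[
v_D=\prod_{i\in D}v_i,\qquad z_D=t^{w(D)-k\eps(D)}v_D,\qquad
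\widetilde F_h=\sum_\pi\prod_D\si(z_D).
\]
We recover $F_h(t,v/t^k)$ by taking $v_0=v$, $v_{n+1}=1/v$, and $v_i=1$ otherwise.

Each $\si(z_D)$ expands as a power series in $t$. Its coefficients are Laurent polynomials in the $v_i$, unless $\eps(D)=1$ and $w(D)=k$. In this case we call $D$ \emph{resonant}. Thus the coefficients of $\widetilde F_h$ have at most simple poles, which lie on the distinct irreducible hypersurfaces $v_D=1$, for $D$ a resonant cut. The \emph{residue} at $D$ is the restriction of $(1-v_D)\widetilde F_h$ to $v_D=1$.

Let $D$ be a resonant cut. Keep the nodes of $D$ and the segments between them. Replace each of the $k$ segments leaving $D$ by a half-line pointing to the right, called a \emph{ray}. The resulting structure, in which abscissas are not specified, is a \emph{half-walk}. It consists of a path from the origin to a ray, and of $(k-1)/2$ \emph{arcs}, each joining two rays. Its rays lie in distinct rows. From now on rays are counted among segments.

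Admissible partitions of a half-walk are defined as before. Let
\[
L_D=\sum_{\pi}\prod_E\si(z_E),\qquad\text{restricted to } v_D=1,
\]
where $\pi$ runs over the admissible partitions of $D$, and $E$ over the cuts of $\pi$. The complement of $D$ also gives a half-walk $D'$, once we reflect it in a vertical line and take the endpoint as its origin.

\begin{Lemma}\label{lem:residue}
The residue of $\widetilde F_h$ at $D$ is $L_DL_{D'}$, with the variables inverted in the second factor.
\end{Lemma}

\begin{proof}
Only the partitions having $D$ as a cut contribute. Such a partition amounts to a partition of $D$ and a partition of its complement, and it is admissible if and only if both are. If a cut $E$ contains $D$ and has complement $U$, then $z_E=t^{w(U)}v_U^{-1}$, divided by $t^k$ if $U$ contains the endpoint. This is the weight of $U$ in $D'$.
\end{proof}

\subsection{Factorization into blocks}

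A half-walk is \emph{connected} if every gap between its lowest and highest rows contains at least one bond. In a connected half-walk, a bond that is alone in its gap is called a \emph{link}. The links split the rows into intervals, called \emph{blocks}. The nodes of a block are those that touch one of its rows, so that each link belongs to two blocks.

The \emph{pivot} of a block is the origin, if the block contains it. Otherwise, it is the link of the block that lies on the side of the origin. The other links of the block are its \emph{exits}.

Given a set $E$ of nodes of a block $B$, let $\bar E$ consist of $E$ and of all the nodes separated from $B$ by a link of $E$. Its width $w(\bar E)$ counts the segments leaving $E$ in the rows of $B$, together with the rays that lie beyond the links of $E$. Define
\[
L_B=\sum_\pi\prod_E\si(z_{\bar E}).
\]
Here $\pi$ runs over the ordered partitions of the nodes of $B$ that make the segments disjoint in each row of $B$, and $E$ over the cuts of $\pi$.

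\begin{Lemma}\label{lem:blocks}
If $D$ is not connected, then $L_D=0$. Otherwise, $L_D=\prod_BL_B$, the product being taken over all blocks.
\end{Lemma}

\begin{proof}
Write $\xi_0=v_0/t^k$ and $\xi_i=v_i$ for $i\neq0$, so that $z_E=t^{w(E)}\prod_{i\in E}\xi_i$ for $E\subseteq D$.

Let us first drop the condition $v_D=1$, and take $t$ and the $\xi_i$ small. Then $\si(z_D)L_D$ counts the self-avoiding placements of $D$ at negative abscissas. The weight of a placement is $t^{\ell}\prod_i\xi_i^{-u_i}$, where $\ell$ is the total length of the segments, the rays being stopped at abscissa $0$. If $D$ is not connected, it splits into two parts with no common row, and this series is the product of the series of the two parts. Neither factor has a pole along $z_D=1$. Hence $L_D$ vanishes when $z_D=1$, that is, when $v_D=1$.

Now let $D$ be connected and $z_D=1$. The weight of a placement is then invariant by translation, up to the choice of a common abscissa where the rays stop, on which it no longer depends. Self-avoidance is checked row by row, hence block by block. Fix an admissible partition of each block. The corresponding placements, up to translation, are parametrized by the distances between consecutive classes in each block, and these distances are independent. Their series is therefore the product of the terms $\si(z_{\bar E})$. It converges absolutely on a non-empty open set, since the monomials $z_{\bar E}$ are multiplicatively independent. On this set, we may sort the placements according to the partition of $D$ that they induce. This gives the terms of $L_D$ that are compatible with our choice. It remains to sum over all choices.
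\end{proof}

For a gap $g$ of a connected half-walk, let $\ell(g)\ge1$ be the number of its bonds. Let $\rho(g)$ be the number of rays on its \emph{far} side, that is, the side that does not contain the origin. As segments other than rays have two nodes,
\begin{equation}\label{eq:parity}
\ell(g)\equiv\rho(g)\pmod 2.
\end{equation}
If $p$ is the link of the gap $g$, we write $\rho(p)=\rho(g)$.

\section{Half-walks of minimal order}\label{sec:order}

\subsection{A cancellation}

Fix a block $B$, with pivot $p$. An \emph{arrangement} of $B$ is the choice of a linear order on the segments of each of its rows, with the ray (if any) in last position. Write $a\prec b$ if the nodes $a$ and $b$ touch a common row of $B$, and the segment of $a$ precedes that of $b$ in this row. A partition is admissible if and only if, for some arrangement, $a$ lies in an earlier class than $b$ whenever $a\prec b$. This arrangement is then unique.

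We only consider arrangements for which $\prec$ has no cycle. Two bonds of the same gap cannot be partners in both rows, as they would form a closed loop. Hence $\prec$ orders the bonds of each gap, from left to right.

For each cut containing $p$, let us write $\si(z)=-1+1/(1-z)$ and expand the product. We say that the cut is \emph{marked} when the second term is chosen. A term of $L_B$ now consists of an arrangement, a compatible partition, and a set of marked cuts. Its factors are as follows.
\begin{itemize}
\item[--] A cut $E$ that does not contain $p$ gives a factor of order $w(\bar E)$. This order is at least $2$, because $\bar E$ contains neither end of the walk.
\item[--] A marked cut $E$ gives a factor of order $\max(0,k-w(\bar E))$.
\item[--] Any other cut gives $-1$.
\end{itemize}
In particular, $\ord L_B\ge0$. Let $X$ be the union of the classes that precede the class of $p$. Let $Y$ be the first marked cut, or the set of all nodes of $B$ if no cut is marked. We call $Z=Y\setminus X$ the \emph{zone}. It contains $p$ in its first class. The next lemma is a variant of the reciprocity for order polynomials.

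\begin{Lemma}\label{lem:zone}
Fix all the data of a term, except for the partition of $Z$. The sum of $(-1)^{r-1}$ over the possible partitions of $Z$, with $r$ the number of classes, is $(-1)^{|Z|-1}$ if every node of $Z\setminus\{p\}$ has a predecessor in $Z$. It is $0$ otherwise.
\end{Lemma}

\begin{proof}
Assume that $x\neq p$ has no predecessor in $Z$, and fix the partition of $Z\setminus\{x\}$. Suppose that $i$ classes come before the first successor of $x$ (all of them, if $x$ has no successor). Then $x$ can join one of these classes, or form a new class just after one of them. The two possibilities have opposite signs.

If there is no such node, remove instead a node $x\neq p$ with no successor in $Z$. Suppose that $j$ classes come after its last predecessor. Then $x$ can join one of them, or form a new class in $j+1$ ways. This gives a factor $-1$, and we conclude by induction.
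\end{proof}

The terms that remain after this summation are called \emph{reduced}. In a reduced term, every node of $Z$ is reached from $p$ by a $\prec$-increasing chain within $Z$.

\begin{Lemma}\label{lem:partner}
In a reduced term, either $Z=\{p\}$, or $p$ has a partner in $B$ and this partner is in $X$. Consequently, $\ord L_B\ge2$ if $p$ is the origin or $\rho(p)\ge3$. More precisely, a term with $X=\emptyset$ has order at least $k-1$ in the first case, and at least $\rho(p)-1$ in the second.
\end{Lemma}

\begin{proof}
The pivot touches only one row of $B$. If $Z\neq\{p\}$, then $p$ has a successor in $Z$. So its segment is not a ray, and it has a partner $x$. This partner precedes every successor of $p$. Hence $x\in Y$, and $x$ cannot be reached from $p$, since this would create a cycle. Thus $x\in X$.

A term with $X\ne\emptyset$ has order at least $2$. If $X=\emptyset$, then $Y=\{p\}$. In both cases considered, $B$ has other nodes than $p$, so $Y$ is a marked cut. The width of $\bar Y$ is $1$ in the first case, and $k-\rho(p)+1$ in the second.
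\end{proof}

\subsection{A lower bound}

Let $b(D)$ be the number of bonds of a half-walk $D$.

\begin{Proposition}\label{prop:bound}
Every half-walk satisfies $b(D)+\ord L_D\ge(5k-9)/2$. If equality holds, then $D$ is connected and has the following properties.
\begin{itemize}
\item[(i)] It occupies $k$ rows, which we number from $1$ to $k$ upwards, and each of them contains a ray.
\item[(ii)] The origin lies in an odd row $a$, with $3\le a\le k-2$.
\item[(iii)] We have $\ell(g)=2$ if $\rho(g)$ is even, $\ell(g)=1$ if $\rho(g)=1$, and $\ell(g)\in\{1,3\}$ otherwise.
\item[(iv)] Rows $1$ and $k$ are blocks with $L_B=1$, and all other blocks have order exactly $2$.
\end{itemize}
\end{Proposition}

\begin{proof}
By Lemma~\ref{lem:blocks}, we may assume that $D$ is connected. Every link is the pivot of one block. Hence Lemma~\ref{lem:partner} gives
\[
b(D)+\ord L_D\ \ge\ 2+\sum_g\Bigl(\ell(g)+2\cdot\mathbf 1_{\ell(g)=1,\ \rho(g)\ge3}\Bigr).
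\]
By~\eqref{eq:parity}, the summand is at least $2$ if $\rho(g)$ is even, at least $1$ if $\rho(g)=1$, and at least $3$ otherwise.

Suppose that $s$ rays lie strictly above the origin. Then each value $\rho=1,\ldots,s$ is taken by some gap above the origin. These gaps contribute at least $1+2+3+2+3+\cdots$, with $s$ terms. This sum is at least $5s/2-2$, with equality if and only if $s$ is even and positive. The same holds below the origin. As at least $k-1$ rays lie outside the row of the origin, the total is at least $2+5(k-1)/2-4=(5k-9)/2$. Properties (i)--(iv) express that all these inequalities are tight.
\end{proof}

We say that $D$ is \emph{extremal} if equality holds.

\subsection{The blocks of an extremal half-walk}

We shall see that only four kinds of blocks occur. The first two occupy two rows $i$ and $i+1$, and do not contain the origin. We describe them when they lie above the origin; the other case is the mirror image.
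\begin{itemize}
\item[--] In a \emph{hook}, the path that comes through the pivot visits rows $i,i+1,i$, and ends with the ray of row $i$. The exit is the first node of the ray of row $i+1$.
\item[--] In a \emph{pass}, the path that comes through the pivot visits rows $i,i+1$, and continues through the exit. The other bond forms an arc between the rays of rows $i$ and $i+1$.
\end{itemize}
The other two contain the origin, and occupy rows $a-1,a,a+1$.
\begin{itemize}
\item[--] In a \emph{double hook}, the path from the origin visits either rows $a,a-1,a,a+1,a$ or rows $a,a+1,a,a-1,a$, and ends with the ray of row $a$. The exits are the first nodes of the rays of rows $a\pm1$. There are thus two double hooks.
\item[--] In a \emph{mixed block}, $a=3$, and the path from the origin visits rows $3,2$ and continues through the lower exit. An arc visits rows $2,3,4,3$. The upper exit is the first node of the ray of row $4$. The mirror image, with $a=k-2$, is also called mixed.
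\end{itemize}

\begin{Proposition}\label{prop:blocks}
Let $B$ be a block of an extremal half-walk, other than rows $1$ and $k$. Then $B$ is of one of the following kinds, and $[t^2]L_B$ is a Laurent polynomial in the $v_i$. Its value when all $v_i$ equal $1$ is:
\[
\begin{array}{c|c|c|c|c}
\text{hook, }\rho(p)\ge5&\text{hook, }\rho(p)=3&\text{pass, }\rho(p)=3&
\text{double hook}&\text{mixed}\\ \hline
+1&0&-1&-1&+1
\end{array}
\]
\end{Proposition}

\begin{proof}
\emph{Case 1: the pivot is a link with $\rho(p)=3$.} By (iii), the block has two rows and four nodes: the pivot $p$, two bonds $x\prec x'$, and an exit $b$. In each row, the last node starts the ray and the other two are partners. The bonds $x$ and $x'$ cannot be partners in both rows. This leaves three structures: the hook, the pass, and the hook with $p$ and $b$ exchanged.

We abbreviate $z_{\bar E}$ by listing the nodes of $E$. For the hook, the constraints are $u_p,u_x<u_{x'}<u_b$, so that
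\[
L_B=\bigl(1+\si(z_p)+\si(z_x)\bigr)\,\si(z_{px})\,\si(z_{pxx'}).
\]
Up to monomials in the $v_i$, we have $z_p=z_{px}=z_{pxx'}=t^{-2}$ and $z_x=t^2$. Hence the coefficients of $L_B$ are Laurent polynomials. They vanish when all $v_i$ equal $1$, because $1+\si(q)+\si(1/q)=0$.

Exchanging $p$ and $b$ gives the same formula, but now $z_{bx}$ and $z_{bxx'}$ have order $2$. Thus $\ord L_B\ge4$, which (iv) excludes.

For the pass, the constraints are $u_p,u_x,u_b<u_{x'}$. We distinguish four cases, according to whether $u_p\le u_x$ and whether $u_b\le u_x$. In the case where both hold, the two distances to $x$ are summed independently. This gives
\[
L_B=\si(z_{pxb})\left[\frac1{(1-z_p)(1-z_b)}+\frac{\si(z_{px})}{1-z_p}
+\frac{\si(z_{xb})}{1-z_b}+\si(z_x)\bigl(1+\si(z_{px})+\si(z_{xb})\bigr)\right].
\]
Up to monomials in the $v_i$, we have $z_p=z_{px}=z_{pxb}=t^{-2}$ and $z_b=z_x=z_{xb}=t^2$. Again the coefficients are Laurent polynomials. When all $v_i$ equal $1$, we find $L_B=-t^2/(1-t^2)^3$.

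\medskip\noindent
\emph{Case 2: the pivot is the origin, or a link with $\rho(p)\ge5$.} Consider a reduced term of order $2$. By Lemma~\ref{lem:partner}, $X$ is not empty. Hence $X$ is a single class with $w(\bar X)=2$, and every marked cut has order $0$. So either $Y$ is the whole block, or $w(\bar Y)\ge k$. Since there are only $k$ rows, we obtain in both cases:
\begin{equation}\label{eq:Y}
\text{$Y$ contains the exits, and in each row of $B$ some segment leaves $Y$.}
\end{equation}

The nodes of $X$ have the same abscissa. Thus $X$ is a union of \emph{runs}, that is, of sequences of bonds in consecutive gaps, each being the partner of the next. Each end of a run contributes $1$ to $w(\bar X)$, unless it is an exit $b$, which contributes $\rho(b)\ge1$ instead. Therefore $X$ is a single run, and any exit $b$ in $X$ has $\rho(b)=1$.

We claim that $Z\ne\{p\}$. Otherwise, by~\eqref{eq:Y}, the exits are in $X$. If $p$ is a link, the block then has $\rho(p)-1\ge4$ rows, while segments leave $Y$ in at most two of them. If $p$ is the origin, the run crosses the whole block, which has at least three rows, and segments leave $Y$ only in the row of $p$. Both situations contradict~\eqref{eq:Y}. By Lemma~\ref{lem:partner}, it follows that the run $X$ begins with the partner of $p$. In particular, it lies on one side of the row of $p$.

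Consider now one side of the row of $p$ into which $B$ extends. Let $g_1,g_2,\ldots$ be the successive gaps on this side, up to that of the exit. By (iii), $\ell(g_1)=2$. Moreover, either $\ell(g_2)=1$, or $\ell(g_2)=3$ and $\ell(g_3)=2$. We will use the following rule.

\smallskip
\begin{itemize}
\item[(R)] \emph{If $g_{i+1}$ contains a bond of $Z$, then so does $g_i$. In their common row, the partner of the leftmost bond of $Z$ in $g_i$ is either a bond of $g_i$, or a bond of $X$ in $g_{i+1}$.}
\end{itemize}
\smallskip

\noindent
Indeed, let $f$ be the leftmost bond of $Z$ in $g_{i+1}$. An increasing chain from $p$ to $f$ first enters $g_{i+1}$ at $f$, and does so from $g_i$. So $f$ has a predecessor in $Z$ that lies in $g_i$. The leftmost bond of $Z$ in $g_i$ then precedes $f$ as well, and so does its partner. This partner is thus in $Y$. If it lies in $g_{i+1}$, it is not in $Z$, by the choice of $f$. This proves (R).

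\smallskip
Suppose first that $g_2$ contains a bond of $Z$, and apply (R) with $i=1$. A bond of $X$ in $g_2$ would be the partner of a bond of $X$, not of $Z$. So the two bonds of $g_1$ are partners in the next row, and $X$ does not extend beyond $g_1$. In particular the exit is in $Z$.

Assume that $\ell(g_2)=3$. In the row between $g_1$ and $g_2$, the rightmost bond of $g_2$ starts the ray, and the other two are partners. The leftmost one is in $Y$, hence in $Z$. The gap $g_3$ contains a bond of $Z$, as the exit is in $Z$. By (R) with $i=2$, the two leftmost bonds of $g_2$ are also partners in the next row. They form a closed loop, which is impossible. Hence $\ell(g_2)=1$, and the exit starts a ray. We say that this side is \emph{closed}.

\smallskip
Suppose now that $g_2$ contains no bond of $Z$. By (R), no later gap does. So the exit is in $X$, and the run crosses all the gaps on this side. If $\ell(g_2)=3$, then no segment leaves $Y$ in the row between $g_2$ and $g_3$, contradicting~\eqref{eq:Y}. Hence $\ell(g_2)=1$, and $X$ consists of a bond of $g_1$ and of an exit $b$ with $\rho(b)=1$. We say that this side is \emph{open}.

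\smallskip
If $p$ is a link, the exit has $\rho\ge3$, so the only side is closed. The block is a hook, $X$ is reduced to the partner of $p$, and $|Z|=3$.

If $p$ is the origin, the side that does not contain $X$ is closed. Its two bonds are therefore not partners in the row of $p$. So one of them starts the ray of this row, and the other is the partner of the remaining bond of the opposite side. If that side is closed, we have a double hook, with $|X|=1$ and $|Z|=6$. If it is open, we have a mixed block, with $|X|=2$ and $|Z|=5$.

In each of these three cases, the arrangement and the set $X$ are determined by the block. Every node is an exit or is followed by an increasing chain that ends at an exit, so $Y$ is the whole block by~\eqref{eq:Y}. Conversely, these data do define a reduced term. By Lemma~\ref{lem:zone}, $[t^2]L_B=(-1)^{|Z|-1}v_{\bar X}$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:key}}

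By Lemma~\ref{lem:residue} and Proposition~\ref{prop:bound}, all residues of $t^{|h|}\widetilde F_h$ have order at least $5k-9$. So the coefficients of $t^j$, for $j<5k-9$, have no poles and are Laurent polynomials.

At order $5k-9$, the residue at $D$ vanishes unless $D$ and $D'$ are both extremal. In that case it is given by a Laurent polynomial $R_D$, by Lemma~\ref{lem:blocks} and Proposition~\ref{prop:blocks}. Hence this coefficient differs from $\sum_DR_D\,\si(v_D)$ by a Laurent polynomial.

Let us now return to a single variable $v$. To prove~\eqref{eq:goal}, we must check that the values of the $R_D$ at $v_i=1$ add up to $8$. The sum runs over all pairs $(h,D)$. Equivalently, it runs over pairs of extremal half-walks, a left one and a right one, which form a single path once their rays are joined.

By Proposition~\ref{prop:blocks}, a half-walk gives a non-zero value only if all its blocks with $\rho(p)\ge5$ are hooks, and all those with $\rho(p)=3$ are passes. Label the rays by their rows. If $a\ge5$, the pass in rows $2$ and $3$ contains an arc joining rays $2$ and $3$. If $a=3$ and the block of the origin is mixed, there is again such an arc. Thus rays $2$ and $3$ are joined unless $a=3$ and the block of the origin is a double hook. Symmetrically, rays $k-2$ and $k-1$ are joined unless $a=k-2$ and this block is a double hook.

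The two halves cannot join the same two rays, as this would create a closed loop. So one half has $a=3$, the other has $a=k-2$, and both origins lie in double hooks. The arcs of the first half join the pairs of rays
\[
\{1,2\};\quad \{2i,2i+1\}\ \text{ for } 4\le 2i\le k-5;\quad \{k-3,k\},\ \{k-2,k-1\},
\]
and its origin is joined to ray $3$. The second half is the mirror image of this pattern. Together they do form a single path, which follows the rays in the order
\[
3,\ 2,\ 1,\ 4,\ 5,\ \ldots,\ k-3,\ k,\ k-1,\ k-2.
\]
Each half consists of a double hook, some hooks and one pass, and so has value $(-1)(-1)=1$. There are two ways to decide which half is on the left, and two double hooks for each half. The sum is thus $8$. \qed

\section{Nature of the series}\label{sec:nature}

\subsection{A fixed value of $y$}

We denote by $\cs_p$ the completed algebraic closure of $\qs_p$, with $|p|=1/p$.

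\begin{Proposition}\label{prop:padic}
Let $y\in\cs_p$. Assume that $|y|>1$ if $p$ is odd, and that $|y|>4$ if $p=2$. Then $G(t,y)\in\cs_p[[t]]$ is not D-finite.
\end{Proposition}

\begin{proof}
Let $a_n=[t^n]G(t,y)$. For $c\ge1$ and $n\in\zs$, define
\[
A_c(n)=\sum_{m\in\zs,\ m\le n/c}y^m\,p_{c,n-cm}(m).
\]
The values of the polynomials $p_{c,j}$ are integers. So this series converges, and $|A_c(n)|\le|y|^{n/c}$. Walks ending at abscissa $m\le0$ give a bounded contribution to $a_n$, and so do the terms of $A_c(n)$ with $m\le0$. Hence~\eqref{eq:layers} implies that, for each $C\ge1$,
\begin{equation}\label{eq:asympt}
\Bigl|a_n-\sum_{c\le C}A_c(n)\Bigr|\le|y|^{n/(C+1)}\qquad(n\ge0).
\end{equation}
Moreover, for fixed $n$, the function
\begin{equation}\label{eq:cont}
s\longmapsto y^{-s}A_c(n+cs)=\sum_{m\le n/c}y^m\,p_{c,n-cm}(m+s)
\end{equation}
extends continuously from $\zs$ to $\zs_p$, since the last series converges uniformly.

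Assume that $G(t,y)$ is D-finite. Then there are polynomials $q_0,\ldots,q_r$, with $q_r\neq0$, such that $\sum_iq_i(n)a_{n+i}=0$ for $n$ large~\cite{Stanley}. We may take their coefficients of absolute value at most $1$. Let $B_c(n)=\sum_iq_i(n)A_c(n+i)$.

We show by induction on $c$ that $B_c=0$. If $B_1,\ldots,B_{c-1}$ vanish, then~\eqref{eq:asympt} gives $|B_c(n)|=O(|y|^{n/(c+1)})$. For fixed $n$, the quantity $y^{-s}B_c(n+cs)$ therefore tends to $0$ as $s\to+\infty$. By~\eqref{eq:cont}, it is a continuous function of $s\in\zs_p$. Since large integers are dense in $\zs_p$, it vanishes identically. Thus every sequence $A_c$ satisfies the same recurrence as $(a_n)$.

Now let $k\ge7$ be odd. By Proposition~\ref{prop:key},
\[
A_k(5k-9+km)=8y^m+\sum_{m'<m}y^{m'}p_{k,\,5k-9+k(m-m')}(m').
\]
The coefficients in the sum are even integers, and our assumption on $y$ means that $|2/y|<|8|$. So the first term dominates, and $\limsup_n|A_k(n)|^{1/n}=|y|^{1/k}$. These growth rates are distinct. Hence the sequences $A_k$ are linearly independent, even when restricted to large $n$. But for $n$ large, the solutions of the recurrence form a space of dimension at most $r$. This is a contradiction.
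\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:one}]
The coefficients of a differential equation for $G(t,y)$ solve a linear system over $\qs(y)$. So if there is an equation over $\cs$, there is one over $\qs(y)$, and it is preserved by any embedding of $\qs(y)$ in $\cs_p$.

A transcendental $y$ can be sent to a transcendental element of $\qs_3$ of absolute value $3$. If $y$ is rational and not one of the excluded values, then $y$ or $1/y$ satisfies the assumption of Proposition~\ref{prop:padic} for some $p$. We conclude because $G(t,y)=G(t,1/y)$.
\end{proof}

The same proof applies to many algebraic numbers. For instance, it covers $y=e^{i\theta}$ when $2\cos\theta$ is a rational number whose denominator does not divide $4$.

\subsection{The series in two variables}

\begin{proof}[Proof of Theorem~\ref{thm:two}]
A non-trivial equation in $t$ remains non-trivial for all but finitely many values of $y$. It is thus excluded by Theorem~\ref{thm:one}.

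An equation in $y$ would give a recurrence
\[
\sum_{i=0}^rq_i(m,t)\,G_{m+i}(t)=0,
\]
valid for $m$ large, with polynomial coefficients and $q_0\neq0$. By~\eqref{eq:layers}, it reads
\[
\sum_{c\ge1}t^{cm}Q_c(m;t)=0,\qquad
Q_c(m;t)=\sum_{i=0}^rq_i(m,t)\,t^{ci}P_c(m+i;t)\in\cs[m][[t]].
\]
Let $k\ge7$ be odd and larger than the order of $q_0$ in $t$. By Proposition~\ref{prop:key}, the term $i=0$ of $Q_k$ has smaller order than all the others, so that $Q_k\ne0$.

Take then the least $c$ such that $Q_c\neq0$, and let $q(m)t^j$ be the first non-zero term of $Q_c$. For $m>j$, the coefficient of $t^{cm+j}$ in the above sum is $q(m)$. So $q$ has infinitely many roots, a contradiction.

Finally, $G$ is obtained from the series counting SAW by length and endpoint by setting the variable of the ordinate to $1$. This operation preserves D-finiteness~\cite{Lipshitz}.
\end{proof}

\section{Final comments}\label{sec:final}

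\subsection{The length generating function}

The $c$-th layer is attached to the points where $t^cy=1$. If $|y|>1$ for a $p$-adic absolute value, these points lie inside the unit disk, where the sum over skeletons converges. They lie on distinct circles, which is what separates the layers in the proof of Proposition~\ref{prop:padic}. When $y=1$ they all lie on the unit circle, for every absolute value, and we see no way to tell the layers apart. Whether $\sum_nc_nt^n$ is D-finite thus remains open.

The other nine exceptions are less serious for $y\neq-1$. The eight values $\pm2^{\pm1}$, $\pm4^{\pm1}$ escape only because the coefficient in Proposition~\ref{prop:key} is divisible by $8$. Any proof that infinitely many of the $2$-adic sequences $A_k$ are non-zero would settle them.

\subsection{Other questions}

The expansion of Section~\ref{sec:def} makes sense on $\zs^d$, with the lines parallel to the first axis as rows. However, the rows then form a lattice of dimension $d-1$, and our description of extremal half-walks does not carry over. It would also be interesting to know whether $G(t,y)$ satisfies a non-linear algebraic differential equation. Our argument treats the layers one at a time, and uses linearity in an essential way.

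\end{document}
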